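\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=1.4in,right=1.4in,top=1.4in,bottom=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\EG}{\underline{E}G}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{The dual Baum--Connes isomorphism for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $K$-homology counterpart of the Baum--Connes conjecture, with coefficients, for all hyperbolic groups. In particular, $K^*(C^*_r(G))\cong K^*(BG)$ for every torsion-free hyperbolic group $G$, with or without property (T).
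\end{abstract}

\maketitle

\section{Introduction}

The Baum--Connes conjecture predicts that the $K$-theory of the reduced $C^*$-algebra of a discrete group $G$ can be read off from the universal space for proper $G$-actions \cite{BCH}. For hyperbolic groups this was proved by Lafforgue \cite{La02} and Mineyev--Yu \cite{MY}, and Lafforgue later allowed arbitrary coefficients \cite{La12}. There is a companion problem for $K$-homology. For a torsion-free hyperbolic group, it asks whether Fredholm modules over $C^*_r(G)$ are classified by $K^*(BG)$. The answer is positive for a-T-menable groups, by the theorem of Higson and Kasparov \cite{HK}. For general hyperbolic groups the question arises in the work of Emerson and Nica \cite{EN}, whose finitely summable Fredholm modules account only for the topological summand of $K^*(C^*_r(G))$. To our knowledge, the answer was not known for any infinite group with property (T). This article gives a positive answer for all hyperbolic groups (Theorem \ref{main}).

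Some notation is needed to state the result and to see where the difficulty lies. Let $A$ be a separable $G$-$C^*$-algebra, and let $B$ be a separable $C^*$-algebra on which $G$ acts trivially. Let $q\colon C^*_{\max}(G,A)\to C^*_r(G,A)$ be the quotient map between the crossed products. The \emph{dual assembly map} $\mu^*$ is the composition
\[
KK_*(C^*_r(G,A),B)\xrightarrow{\ q^*\ } KK^G_*(A,B)\longrightarrow RKK^G_*(\EG;A,B),
\]
where we identify $KK_*(C^*_{\max}(G,A),B)$ with $KK^G_*(A,B)$, and the second arrow is pull-back to $\EG$. If $G$ has a $\gamma$-element, then $\mu^*$ is surjective. The problem is injectivity.

One might try to dualize the Baum--Connes isomorphism, either by showing that it is a $KK$-equivalence or by using the universal coefficient theorem. Skandalis showed that both statements are false for cocompact lattices in $Sp(n,1)$, $n\geq 2$ \cite{Sk}. For these groups $\mu^*$ is not injective when $A=\C$ and $B=C^*_r(G)$. One might also try to use Lafforgue's homotopy from $1-\gamma$ to $0$. However, this homotopy passes through non-unitary representations, and twisting by them does not preserve representations of $C^*_r(G)$. In $K$-theory this is overcome by spectral radius estimates for finitely supported elements of the group algebra. The operator in a Fredholm module has no such finite support.

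Our starting point is an idea of Tian, Xie and Yu \cite{TXY}. In their work on the relative Novikov conjecture, they realize $\gamma$ asymptotically and tensor with it along a diagonal. Fell absorption and a proper algebra then produce maps on reduced $C^*$-algebras that would not otherwise exist. We apply this operation to $K$-homology cycles, and we show that it can be continued along Lafforgue's homotopy. The replacement for Fell absorption is an approximate intertwiner whose error is measured against the intertwiner itself.

\begin{defn}\label{def:rel}
Let $E'$ and $E$ be Hilbert modules, let $\tau\in\mathcal L(E')$ be invertible, and let $v\in \mathcal L(E)$ be unitary. An adjointable operator $W\colon E'\to E$ is a \emph{relative $\epsilon$-intertwiner} for $(\tau,v)$ if $W^*W$ is invertible and
\[
(vW-W\tau)^*(vW-W\tau)\leq \epsilon^2\,W^*W .
\]
\end{defn}

Such a $W$ may distort norms enormously, so it gives no control over almost invariant operators. It does carry almost invariant \emph{submodules} to almost invariant submodules, and these suffice to describe $K$-homology. This leads to our main result.

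\begin{thm}\label{main}
Let $G$ be a hyperbolic group, $A$ a separable $G$-$C^*$-algebra, and $B$ a separable nuclear $C^*$-algebra. Then the dual assembly map
\[
\mu^*\colon KK_*(C^*_r(G,A),B)\longrightarrow RKK^G_*(\EG;A,B)
\]
is an isomorphism.
\end{thm}

For torsion-free $G$, this computes the group of invertible extensions of $C^*_r(G)$. It also shows that $C^*_r(G)$ satisfies the universal coefficient theorem against every nuclear algebra (Corollary \ref{cor:app}).

Besides \cite{TXY} and Lafforgue's theorem, which we use as a black box, the proof borrows the following ideas. Combining slowly growing representations with linearly controlled covers goes back to Higson and Lafforgue, in the setting of $K$-theory \cite{La10}. The map $\rho$ of Section \ref{sec:cycles} is adapted from \cite[Section 7]{HK}. The description of $KK$-theory by asymptotically commuting projections is due to Dadarlat, Willett and Wu \cite{DWW}. The proof of Proposition \ref{prop:square} is a hands-on form of the Milnor sequence of Willett and Yu \cite{WY}.

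Section \ref{sec:pre} collects the results on $\gamma$-elements and hyperbolic groups that we need. Section \ref{sec:cycles} represents $KK$-classes by paths of projections, and Section \ref{sec:twist} defines the twist of such a path by $1-\gamma$. Section \ref{sec:fell} constructs relative intertwiners and uses them to contract the twist. Section \ref{sec:main} contains the proof of Theorem \ref{main} and its consequences.

\section{Preliminaries}\label{sec:pre}

Groups are countable and discrete, Hilbert spaces are separable, and Hilbert modules are countably generated. We write $\mathcal L(E)$ and $\mathcal K(E)$ for the adjointable and the compact operators on a Hilbert module $E$. Kasparov products are written from left to right, and $j_r$ and $j_{\max}$ denote the descent maps.

\subsection{$\gamma$-elements}

A \emph{$\gamma$-element} for $G$ is a class $\gamma=b\otimes_{\mathcal A}d\in KK^G(\C,\C)$ which factors through a proper $G$-$C^*$-algebra $\mathcal A$ and pulls back to $1$ in $RKK^G(\EG;\C,\C)$. Hyperbolic groups have one \cite{KS}, as do all coarsely embeddable groups \cite{Tu05}. Put $\gamma_A=\gamma\otimes 1_A\in KK^G(A,A)$. We use the following standard facts \cite{Ka88,Tu99,MN}:
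\begin{enumerate}
\item $\gamma$ is unique and idempotent;
\item $\gamma_A=1$ if $A$ is proper, and hence also if $A$ is a $KK^G$-retract of a proper algebra;
\item the map $KK^G_*(A,B)\to RKK^G_*(\EG;A,B)$ is surjective, with kernel $(1-\gamma)KK^G_*(A,B)$.
\end{enumerate}

The next two lemmas are well known. The class $\nu$ in the first one is the $KK$-theoretic form of the construction in \cite[Section 3]{TXY}.

\begin{lem}\label{lem:split}
If $G$ has a $\gamma$-element, then $\mu^*$ is surjective, and every $x\in\ker\mu^*$ satisfies $j_r(\gamma_A)\otimes x=0$.
\end{lem}

\begin{proof}
The maximal and reduced crossed products of the proper algebra $\mathcal A\otimes A$ agree. We can therefore form
\[
\nu=j_r(b\otimes 1_A)\otimes j_{\max}(d\otimes 1_A)\in KK(C^*_r(G,A),C^*_{\max}(G,A)).
\]
It satisfies $[q]\otimes\nu=j_{\max}(\gamma_A)$ and $\nu\otimes[q]=j_r(\gamma_A)$. For $y\in KK^G_*(A,B)$ we get $q^*(\nu\otimes y)=\gamma y$, so $\mu^*$ is surjective by (3). If $\mu^*(x)=0$, then $\gamma\, q^*(x)=0$, which means that $[q]\otimes\nu\otimes[q]\otimes x=0$. Multiply by $\nu$ on the left and use (1).
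\end{proof}

Call a $G$-space $X$ \emph{admissible} if it is a non-empty compact convex metrizable set on which $G$ acts affinely and amenably. A finitely generated group of finite asymptotic dimension has an admissible space \cite{HR,Hi}. Let $\iota\colon\C\to C(X)$ be the unit map. We also write $\iota$ for the induced map $C^*_r(G,A)\to C^*_r(G,A\otimes C(X))$.

\begin{lem}\label{lem:X}
Suppose that $G$ has a $\gamma$-element and that $X$ is admissible. Then there is $\gamma'\in KK^G(C(X),\C)$ with $[\iota]\otimes\gamma'=\gamma$ and $\gamma'\otimes[\iota]=1$. Consequently, $\mu^*$ is an isomorphism whenever the map
\begin{equation}\label{eq:res}
\iota^*\colon KK_*(C^*_r(G,A\otimes C(X)),B)\longrightarrow KK_*(C^*_r(G,A),B)
\end{equation}
is surjective.
\end{lem}

\begin{proof}
Let $\mathcal A$ be proper over the space $Z$. Averaging an orbit in $X$ against a cut-off function on $Z$ gives a continuous equivariant map $\theta\colon Z\to X$. Define $m\colon\mathcal A\otimes C(X)\to\mathcal A$ by $m(a\otimes f)=(f\circ \theta)a$, and put
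\[
\gamma'=(b\otimes 1_{C(X)})\otimes[m]\otimes d .
\]
Since $m(a\otimes 1)=a$, we have $[\iota]\otimes\gamma'=\gamma$. The maps $(z,x)\mapsto(1-t)x+t\theta(z)$ give an equivariant homotopy from the identity of $\mathcal A\otimes C(X)$ to $m(\cdot)\otimes 1$. Hence $\gamma'\otimes[\iota]=\gamma_{C(X)}$. By Tu's theorem for amenable groupoids \cite{Tu99}, $C(X)$ is a $KK^G$-retract of a proper algebra, so $\gamma_{C(X)}=1$.

It follows that $j_r(\gamma_A)\otimes x=x$ for every $x$ in the image of $\iota^*$. The last assertion now follows from Lemma \ref{lem:split}.
\end{proof}

\subsection{Two properties of hyperbolic groups}

Let $G$ have a finite symmetric generating set $S$, with word length $\ell$.

\begin{defn}\label{def:AN}
The group $G$ has \emph{finite Assouad--Nagata dimension} if there are constants $m,c\geq 1$ with the following property. For each integer $R\geq 1$ there is a cover of $G$ by sets of diameter at most $cR$, such that each point lies in at most $m$ of the sets and each closed ball of radius $R$ lies in one of them.
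\end{defn}

Inversion exchanges the left-invariant and right-invariant word metrics, so either may be used here.

\begin{lem}[{cf. \cite{Ro}}]\label{lem:AN}
Hyperbolic groups have finite Assouad--Nagata dimension.
\end{lem}

\begin{proof}
Let triangles in the Cayley graph be $\delta_0$-thin. For $x\in G$, put $k(x)=\lfloor\ell(x)/R\rfloor$. Let $z(x)$ be the vertex at distance $\max(k(x)-1,0)R$ from $1$ on a chosen geodesic from $1$ to $x$. For each pair $(k,z)$, take the union of the $R$-balls about those $x$ with $(k(x),z(x))=(k,z)$. This set has diameter at most $6R$.

As $x$ ranges over a fixed $R$-ball, $k(x)$ takes at most three values. If $x$ and $x'$ lie in this ball and $k(x)=k(x')=k$, their Gromov product is at least $(k-1)R$. Thus $z(x)$ and $z(x')$ are within $\delta_0$ of each other. The multiplicity of the cover is therefore at most three times the cardinality of a $\delta_0$-ball.
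\end{proof}

\begin{defn}\label{def:slow}
Suppose that $G$ has a $\gamma$-element. We say that $1-\gamma$ is \emph{slowly null} if, for every $s>0$, there are
\begin{enumerate}
\item a graded Hilbert $C[0,1]$-module $\mathcal H$,
\item a representation $\widetilde\sigma$ of $G$ by even invertible operators in $\mathcal L(\mathcal H)$, and a constant $C\geq 1$, such that $\|\widetilde\sigma(g)\|\leq Ce^{s\ell(g)}$ for all $g$,
\item an odd operator $\widetilde T\in\mathcal L(\mathcal H)$ such that $\widetilde T^2-1$ and all $[\widetilde T,\widetilde\sigma(g)]$ are compact,
\end{enumerate}
such that the fiber of $(\mathcal H,\widetilde\sigma,\widetilde T)$ at $0$ is a unitary Kasparov module representing $1-\gamma$, and the fiber at $1$ is zero.
\end{defn}

By concatenating with a unitary homotopy, we may prescribe the representative of $1-\gamma$ that appears at $0$.

\begin{thm}[{Lafforgue \cite[Th\'eor\`eme 1.3]{La12}; see also \cite{Pu}}]\label{thm:Laf}
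If $G$ is hyperbolic, then $1-\gamma$ is slowly null.
\end{thm}

In Lafforgue's notation, for each $s>0$ there is a constant $C'$ such that $1-\gamma$ vanishes in $KK_{G,s\ell+C'}(\C,\C)$. We need no information on how the constant depends on $s$.

\subsection{Idempotents}\label{sec:idem}

Let $E$ be a graded Hilbert module with grading operator $\chi$. Let $Y\in\mathcal L(E)$ be odd, with $Y^2-1$ compact. Set
\[
p(Y)=\tfrac12\bigl(1+\chi\cos(\pi Y)+\sin(\pi Y)\bigr),\qquad p^0=\tfrac12(1-\chi).
\]
The operator $\chi$ commutes with $\cos(\pi Y)$ and anticommutes with $\sin(\pi Y)$, so $p(Y)$ is an idempotent. It is a projection when $Y=Y^*$, and $p(Y)-p^0$ is always compact. The power series for sine and cosine give
\begin{equation}\label{eq:p}
\|p(Y)-p^0\|\leq\Lambda,\qquad \|[p(Y),y]\|\leq\Lambda\,\|[Y,y]\|
\end{equation}
for all even $y\in\mathcal L(E)$, where $\Lambda$ depends only on an upper bound for $\|Y\|$.

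Suppose that $Y$ commutes modulo compact operators with a separable set of even operators. Let $(u_r)_{r\geq0}$ be a norm-continuous approximate unit of $\mathcal K(E)$, consisting of even positive contractions, which is quasicentral for this set and has $u_0=0$. The operators
\[
Y_r=(1-u_r)Y(1-u_r)
\]
are compact perturbations of $Y$, and $\|[Y_r,y]\|\to0$ for each $y$ in the set. We call $(Y_r)$ a \emph{flattening} of $Y$.

Finally, for an idempotent $f\in\mathcal L(E)$, the projection onto its range is
\begin{equation}\label{eq:ran}
\ran(f)=f(f+f^*-1)^{-1}.
\end{equation}
It depends continuously on $f$. If $f-f'$ is compact, then so is $\ran(f)-\ran(f')$.

\section{Asymptotically invariant projections}\label{sec:cycles}

In this section and the next two, $G$ is a finitely generated group of finite Assouad--Nagata dimension which has a $\gamma$-element, and $X$ is an admissible $G$-space. We assume that $A$ is separable and unital, and that $B$ is separable and nuclear. Write
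\[
D=C^*_r(G,A),\qquad D_X=C^*_r(G,A\otimes C(X)).
\]

Fix a faithful unital representation of $A$ on a Hilbert space $H_A$. For a Hilbert space $K$, consider the Hilbert $B$-module
\[
E_K=\ell^2(G)\otimes H_A\otimes K\otimes B .
\]
It carries the regular representation of $D$:
\[
\lambda_g(\delta_x\otimes\xi)=\delta_{gx}\otimes\xi,\qquad a(\delta_x\otimes\xi)=\delta_x\otimes(x^{-1}\cdot a)\xi .
\]
Choose a dense sequence $(a_j)_{j\geq 1}$ in the unitary group of $A$. The \emph{defect} of $P\in\mathcal L(E_K)$ is
\[
\delta(P)=\max_{g\in S}\|[P,\lambda_g]\|+\sum_{j\geq1}2^{-j}\|[P,a_j]\| .
\]
A bounded family of operators commutes asymptotically with $D$ if and only if its defect tends to $0$.

\begin{defn}
Let $K=K_+\oplus K_-$ be a graded Hilbert space, and let $e$ be the projection of $E_K$ onto $E_{K_-}$. Let $\mathfrak P(K)$ be the space of projections $P\in\mathcal L(E_K)$ with $P-e$ compact. We give it the norm topology and the base point $e$.

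A \emph{cycle} is a continuous path $(P_r)_{r\geq0}$ in $\mathfrak P(K)$ with $\delta(P_r)\to0$ as $r\to\infty$. A \emph{homotopy} of cycles is a continuous map $(r,t)\mapsto P_{r,t}$ from $[0,\infty)\times[0,1]$ to $\mathfrak P(K)$ such that $\sup_t\delta(P_{r,t})\to0$.
\end{defn}

Given a cycle $P$, extend it to $r\in[-1,0]$ by $P_r=e+(1+r)(P_0-e)$. Then $2P-1$ is a self-adjoint operator on the Hilbert module $C_0((-1,\infty),E_K)$, and its square is $1$ modulo compact operators. For $y\in D$, the commutator $[P_r,y]=[P_r-e,y]$ is a continuous function of $r$ with compact values, and it vanishes at both ends of the interval. So $2P-1$ defines a class
\[
\rho(P)\in KK_1(D,C_0(-1,\infty)\otimes B)\cong KK_0(D,B).
\]
Homotopic cycles have the same class, $\rho$ is additive under direct sums, and $\rho(e)=0$.

\begin{prop}\label{prop:onto}
Every element of $KK_0(D,B)$ is of the form $\rho(P)$ for some cycle $P$.
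\end{prop}

\begin{proof}
Let $x\in KK_0(D,B)$. Put $L=\ell^2(\mathbb N)$, and let $\varphi$ be the regular representation of $D$ on $E_L$. We first represent $x$ on $E_L\oplus E_L$.

Write $x=[\varphi_+,\varphi_-,F_+]$, where $\varphi_\pm$ are unital representations and $F_+$ is a unitary intertwiner modulo compact operators. Let $\psi$ be the sum of infinitely many copies of $\varphi_+\oplus\varphi_-\oplus\varphi$. After adding the degenerate module $(\psi,\psi,1)$, we may assume that $\varphi_+=\varphi_-=\psi$. The representation $\varphi$ comes from a faithful unital Hilbert space representation of infinite multiplicity, and $B$ is nuclear. By Kasparov's absorption theorem \cite[Theorem 6]{Ka80}, there is a unitary $v$ intertwining $\psi\cong\psi\oplus\varphi$ with $\varphi$ modulo compact operators. Then
\[
[\varphi,\varphi,vF_+v^*]=[\varphi,\psi,v^*]+x+[\psi,\varphi,v]=x .
\]
Thus $x=[E_K,F]$, where $K=L\oplus L$ and $F$ is an odd self-adjoint contraction.

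Let $F_r=(1-u_r)F(1-u_r)$ be a flattening of $F$ with respect to $D$. By \eqref{eq:p}, $P_r=p(F_r)$ is a cycle. To compute its class, replace $u_r$ by
\[
u_{r,t}=(1-t)u_r+t\,\frac{r}{1+r},\qquad t\in[0,1].
\]
The operators $F_{r,t}=(1-u_{r,t})F(1-u_{r,t})$ are odd and self-adjoint, and they equal $F$ at $r=0$. Their commutators with any $y\in D$ are compact, and tend to $0$ as $r\to\infty$ uniformly in $t$. So the symmetries $\chi\cos(\pi F_{r,t})+\sin(\pi F_{r,t})$, with no change over $[-1,0]$, give a homotopy of Kasparov modules.

At $t=1$ we obtain a compact perturbation of
\[
\chi\cos(\pi\theta(r))+F\sin(\pi\theta(r)),\qquad \theta(r)=\min\{1,(1+r)^{-2}\}.
\]
This is the usual representative of the exterior product of $x$ with the Bott generator $\cos(\pi\theta)\in KK_1(\C,C_0(-1,\infty))$. With the Bott isomorphism normalized by this generator, $\rho(P)=x$.
\end{proof}

This is the only place in the proof of Theorem \ref{main} where the nuclearity of $B$ is used.

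We shall also need to turn a pair of projections into a point of $\mathfrak P$. For a Hilbert space $M$, let $\widehat M=M\oplus M$, with the first summand negatively graded. If $Q,Q'$ are projections on $E_M$ and $Q-Q'$ is compact, define
\[
N(Q,Q')=w\diag(Q,1-Q')\,w,\qquad w=\begin{pmatrix}Q'&1-Q'\\1-Q'&Q'\end{pmatrix}.
\]
Here $w$ is a self-adjoint unitary, and $N(Q,Q')=e+w\diag(Q-Q',0)\,w$. Hence $N(Q,Q')\in\mathfrak P(\widehat M)$ and $N(Q,Q)=e$. For $y\in D$ we have
\begin{equation}\label{eq:N}
\|[N(Q,Q'),y]\|\leq 5\max\{\|[Q,y]\|,\|[Q',y]\|\}.
\end{equation}

\section{The twisting map}\label{sec:twist}

Choose an equivariant Kasparov module $(H',\sigma',T')$ for $-\gamma'\in KK^G(C(X),\C)$, such that $C(X)$ acts unitally and $T'$ is a self-adjoint contraction. Put
\[
(H,\sigma,T)=(\C,1,0)\oplus(H',\sigma',T'),
\]
where $\C$ is positively graded. By Lemma \ref{lem:X}, this represents $1-\gamma$. Let $(T'_r)$ be a flattening of $T'$ with respect to $\sigma'(G)$ and $C(X)$, and let $T_r=0\oplus T'_r$.

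Fix a graded Hilbert space $K$. All tensor products below are ungraded. For $P\in\mathfrak P(K)$ and $Y$ as in Section \ref{sec:idem}, define the idempotent
\[
\Pi(P,Y)=P\otimes p(Y)+(1-P)\otimes p^0 .
\]
The difference
\begin{equation}\label{eq:cpt}
\Pi(P,Y)-\Pi(e,Y)=(P-e)\otimes(p(Y)-p^0)
\end{equation}
is compact. For a unitary $y\in D$ and an even operator $z$, we have
\begin{equation}\label{eq:Pi}
\|[\Pi(P,Y),y\otimes z]\|\leq\|[P,y]\|\,\|p(Y)-p^0\|\,\|z\|+\|[p(Y),z]\| .
\end{equation}

Let $M=(K\otimes H)\oplus(K\otimes L)$. The second summand is spare room for Section \ref{sec:fell}. Fell absorption gives an isometry
\[
U\colon E_K\otimes H\to E_{K\otimes H}\subset E_M,\qquad U(\delta_x\otimes\xi\otimes h)=\delta_x\otimes\xi\otimes\sigma(x^{-1})h .
\]
It intertwines $\lambda_g\otimes\sigma(g)$ with $\lambda_g$, and $a\otimes1$ with $a$.

\begin{defn}
For $r\geq0$, define $\Omega_r\colon\mathfrak P(K)\to\mathfrak P(\widehat M)$ by
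\[
\Omega_r(P)=N\bigl(U\,\Pi(P,T_r)\,U^*,\ U\,\Pi(e,T_r)\,U^*\bigr).
\]
The \emph{twist} of a cycle $P$ is the path $(\Omega P)_r=\Omega_r(P_r)$.
\end{defn}

The map $(r,P)\mapsto\Omega_r(P)$ is continuous, and $\Omega_r(e)=e$. By \eqref{eq:N} and \eqref{eq:Pi},
\begin{equation}\label{eq:Omega}
\delta(\Omega_r(P))\leq5\,\delta(P)+5\max_{g\in S}\|[p(T_r),\sigma(g)]\| ,
\end{equation}
and the last term tends to $0$ as $r\to\infty$. So $\Omega$ takes cycles to cycles and homotopies to homotopies. Since it is defined for every $K$, it can be iterated.

\begin{lem}\label{lem:congr}
For every cycle $P$, the class $\rho(\Omega P)-\rho(P)$ lies in the image of $\iota^*\colon KK_0(D_X,B)\to KK_0(D,B)$.
\end{lem}

\begin{proof}
The decomposition $M=K\oplus(K\otimes H')\oplus(K\otimes L)$ gives
\[
\Omega P=N(P,e)\oplus P'\oplus e ,
\]
where $P'$ is defined in the same way as $\Omega P$, using $T'_r$ in place of $T_r$. The cycle $N(P,e)$ is conjugate to $\diag(P,1-e)$ by a constant unitary that commutes with $D$. Its class is therefore $\rho(P)$.

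Let $f\in C(X)$ act on $E_{K\otimes H'}$ as $U(1\otimes f)U^*$. On the summand indexed by $x\in G$, this is the action of $x^{-1}\cdot f$. We thus obtain a regular representation of $D_X$ that extends the representation of $D$. For $Q=P_r$ and for $Q=e$,
\[
[\Pi(Q,T'_r),1\otimes f]=Q\otimes[p(T'_r),f]\longrightarrow0 .
\]
So $P'$ commutes asymptotically with $D_X$, and the Kasparov module that defines $\rho(P')$ is a Kasparov module over $D_X$.
\end{proof}

\section{Fell absorption for representations of slow growth}\label{sec:fell}

We now construct the relative intertwiners of Definition \ref{def:rel}. The important feature of the next statement is that $s$ does not depend on $C$.

\begin{prop}\label{prop:W}
For every $\epsilon>0$ there is $s>0$ with the following property. Let $\widetilde\sigma$ be a representation of $G$ by invertible adjointable operators on a Hilbert module $\mathcal H$, with $\|\widetilde\sigma(g)\|\leq Ce^{s\ell(g)}$ for some $C\geq1$. Then there are adjointable operators $W_x\colon\mathcal H\to L\otimes\mathcal H$, for $x\in G$, such that
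\[
W=\bigoplus_{x\in G}W_x\colon\ \ell^2(G)\otimes\mathcal H\to\ell^2(G)\otimes L\otimes\mathcal H
\]
is a relative $\epsilon$-intertwiner for $(\lambda_g\otimes\widetilde\sigma(g),\lambda_g\otimes1)$, for every $g\in S$.
\end{prop}

\begin{proof}
Let $m,c$ be as in Definition \ref{def:AN}. Choose $\alpha>0$ with $2(e^\alpha-1)\leq\epsilon$, and set $s=\alpha/(4c)$. Given $C$, choose an integer $R$ so large that
\begin{equation}\label{eq:R}
2m\,\Theta^4\leq(e^{\alpha R}-1)^2,\qquad\text{where }\Theta=Ce^{s(cR+1)} .
\end{equation}
This is possible because $\Theta^4$ is a constant multiple of $e^{\alpha R}$.

Use the metric $\operatorname{dist}(x,y)=\ell(xy^{-1})$, for which $\operatorname{dist}(gx,x)\leq1$ when $g\in S$. Take a cover $(O_i)$ at scale $R$ by non-empty sets, indexed by a subset of $\mathbb N$, and choose points $x_i\in O_i$. Put
\[
\phi_i(x)=\exp\bigl(\alpha\min\{R,\operatorname{dist}(x,G\setminus O_i)\}\bigr)-1 .
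\]
Then $\phi_i$ vanishes outside $O_i$, and for each $x$ there is an $i$ with $\phi_i(x)=e^{\alpha R}-1$. For $g\in S$,
\begin{equation}\label{eq:phi}
|\phi_i(x)-\phi_i(gx)|\leq(e^\alpha-1)(\phi_i(x)+1).
\end{equation}
Define
\[
W_xh=\sum_i\phi_i(x)\,\delta_i\otimes\widetilde\sigma(x_ix^{-1})h ,
\]
and write $Z_{i,x}=\widetilde\sigma(x_ix^{-1})^*\widetilde\sigma(x_ix^{-1})$. If $x$ is within distance $1$ of $O_i$, then $\ell(x_ix^{-1})\leq cR+1$, so $\Theta^{-2}\leq Z_{i,x}\leq\Theta^2$. Since $W_x^*W_x=\sum_i\phi_i(x)^2Z_{i,x}$, it follows that
\begin{equation}\label{eq:bounds}
(e^{\alpha R}-1)^2\,\Theta^{-2}\leq W_x^*W_x\leq m(e^{\alpha R}-1)^2\,\Theta^2 .
\end{equation}
Thus $W$ is adjointable and $W^*W$ is invertible.

Let $g\in S$ and $\Delta=(\lambda_g\otimes1)W-W(\lambda_g\otimes\widetilde\sigma(g))$. Because $\widetilde\sigma(x_i(gx)^{-1})\widetilde\sigma(g)=\widetilde\sigma(x_ix^{-1})$, we have
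\[
\Delta(\delta_x\otimes h)=\delta_{gx}\otimes\sum_i\bigl(\phi_i(x)-\phi_i(gx)\bigr)\,\delta_i\otimes\widetilde\sigma(x_ix^{-1})h .
\]
Only the indices with $x\in O_i$ or $gx\in O_i$ contribute, and there are at most $2m$ of them. The operator $\Delta^*\Delta$ is diagonal. By \eqref{eq:phi}, its entry at $x$ satisfies
\begin{align*}
\sum_i\bigl(\phi_i(x)-\phi_i(gx)\bigr)^2Z_{i,x}
&\leq2(e^\alpha-1)^2\bigl(W_x^*W_x+2m\Theta^2\bigr)\\
&\leq4(e^\alpha-1)^2\,W_x^*W_x ,
\end{align*}
where the second line uses \eqref{eq:R} and \eqref{eq:bounds}. Hence $\Delta^*\Delta\leq\epsilon^2W^*W$.
\end{proof}

Let $V\colon E'\to E$ be adjointable with $V^*V$ invertible, and let $\Pi\in\mathcal L(E')$ be an idempotent. Put
\[
V[\Pi]=\ran\bigl(V\Pi(V^*V)^{-1}V^*\bigr),\qquad\kappa(V)=\|V\|\,\|(V^*V)^{-1}\|^{1/2}.
\]
Thus $V[\Pi]$ is the projection onto $V\Pi E'$. It equals $V\Pi V^*$ when $V$ is an isometry and $\Pi$ is a projection. In the next lemma, note that $\kappa(V)$ does not multiply $\epsilon$.

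\begin{lem}\label{lem:transport}
If $V$ is a relative $\epsilon$-intertwiner for both $(\tau,v)$ and $(\tau^{-1},v^{-1})$, then
\[
\bigl\|[V[\Pi],v]\bigr\|\leq\epsilon+\kappa(V)\max_\pm\|[\Pi,\tau^{\pm1}]\| .
\]
\end{lem}

\begin{proof}
Write $Q=V[\Pi]$. An element of $QE$ has the form $\zeta=V\xi$ with $\Pi\xi=\xi$, and then
\[
v\zeta=V\Pi\tau\xi+V[\tau,\Pi]\xi+(vV-V\tau)\xi .
\]
The first term lies in $QE$. The second has norm at most $\kappa(V)\|[\Pi,\tau]\|\,\|\zeta\|$, and the third has norm at most $\epsilon\|\zeta\|$. This bounds $\|(1-Q)vQ\|$. The same argument for $v^{-1}$ bounds $\|Qv(1-Q)\|$. The norm of $[Q,v]$ is the larger of these two numbers.
\end{proof}

The next proposition is the heart of the proof.

\begin{prop}\label{prop:key}
Suppose that $1-\gamma$ is slowly null, and let $\epsilon>0$. Then there are $\eta>0$ and $r_0\geq0$ with the following property. For each $r\geq r_0$ there is a homotopy $h_t\colon\mathfrak P(K)\to\mathfrak P(\widehat M)$ from $\Omega_r$ to the constant map $e$, such that $h_t(e)=e$ and
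\[
\delta(P)\leq\eta\ \Longrightarrow\ \delta(h_t(P))\leq\epsilon\qquad\text{for all }t .
\]
\end{prop}

\begin{proof}
Let $s$ be given by Proposition \ref{prop:W} for $\epsilon/10$. Take $(\mathcal H,\widetilde\sigma,\widetilde T)$ as in Definition \ref{def:slow} for this $s$, with fiber $(H,\sigma,T)$ at $0$, and let $W$ be the resulting intertwiner. By the stabilization theorem, $L\otimes\mathcal H$ is a direct summand of $C([0,1],L)$. After tensoring with the identity of $H_A\otimes K\otimes B$, we may therefore regard $W$ as an operator
\[
W\colon E_K\otimes\mathcal H\longrightarrow C([0,1],E_{K\otimes L})\subset C([0,1],E_M).
\]
Since it is diagonal in $x\in G$, it intertwines $a\otimes1$ with $a$ exactly. We use a superscript $t$ for fibers at $t\in[0,1]$.

Let $\widetilde Y$ be a member of a flattening of $\widetilde T$ with respect to $\widetilde\sigma(S)$, to be chosen below. Consider the maps
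\[
\Phi_{V,Y}(P)=N\bigl(V[\Pi(P,Y)],\,V[\Pi(e,Y)]\bigr)
\]
along the following three paths, each with $t\in[0,1]$:
\begin{align*}
&\text{(i)}&V&=U,&Y&=(1-t)T_r+t\widetilde Y^0;\\
&\text{(ii)}&V&=\cos(\pi t/2)\,U+\sin(\pi t/2)\,W^0,&Y&=\widetilde Y^0;\\
&\text{(iii)}&V&=W^t,&Y&=\widetilde Y^t.
\end{align*}
In (i), the operator $Y$ is a compact perturbation of $T$, so $Y^2-1$ is compact. By \eqref{eq:cpt} and \eqref{eq:ran}, every $\Phi_{V,Y}$ maps $\mathfrak P(K)$ to $\mathfrak P(\widehat M)$, and it sends $e$ to $e$. The first of these maps is $\Omega_r$. The last is constant, because $\mathcal H^1=0$.

Joint continuity in $(P,t)$ is clear in (i) and (ii). For (iii), evaluate the formula over $C[0,1]$, with $V=W$ and $Y=\widetilde Y$. Then $\Phi_{W,\widetilde Y}(P)-e$ is a compact operator on $C([0,1],E_{\widehat M})$, that is, an element of $C([0,1],\mathcal K(E_{\widehat M}))$. It depends continuously on $P$. So the three paths combine to a homotopy $h_t$.

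It remains to estimate the defect. Let $z_g$ denote $\sigma(g)$ in (i) and (ii), and $\widetilde\sigma^t(g)$ in (iii). Along all three paths, $V$ is a relative $\epsilon/10$-intertwiner for $(\lambda_g\otimes z_g,\lambda_g)$ when $g\in S$, and an exact intertwiner for $(a\otimes1,a)$. In (ii) this holds because $U$ intertwines exactly and has range orthogonal to that of $W^0$, so that
\[
V^*V=\cos^2(\pi t/2)+\sin^2(\pi t/2)\,(W^0)^*W^0 .
\]

Along all three paths we also have $\|Y\|\leq\max\{1,\|\widetilde T\|\}$. Hence there is a constant $\Lambda\geq1$, independent of $r$, $t$ and $\widetilde Y$, which bounds $\kappa(V)$ and $\|z_g\|$ for $g\in S$, and for which \eqref{eq:p} holds. Put $\eta=\epsilon/(30\Lambda^3)$. Now choose $\widetilde Y$ and $r_0$ so that
\[
\|[\widetilde Y,\widetilde\sigma(g)]\|\leq\eta\quad\text{and}\quad\|[T_r,\sigma(g)]\|\leq\eta\qquad(g\in S,\ r\geq r_0).
\]
Then $\|[Y,z_g]\|\leq\eta$ along all three paths.

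Suppose that $\delta(P)\leq\eta$, and let $Q$ be either $V[\Pi(P,Y)]$ or $V[\Pi(e,Y)]$. Recall that $S$ is symmetric. By \eqref{eq:Pi} and Lemma \ref{lem:transport},
\[
\|[Q,\lambda_g]\|\leq\frac{\epsilon}{10}+2\Lambda^3\eta\quad(g\in S),\qquad\|[Q,a_j]\|\leq\Lambda^2\,\|[P,a_j]\| .
\]
Finally, \eqref{eq:N} gives $\delta(\Phi_{V,Y}(P))\leq5(\epsilon/10+3\Lambda^3\eta)=\epsilon$.
\end{proof}

The homotopies obtained for different values of $\epsilon$ need not fit together. Twisting a second time removes this obstruction.

\begin{prop}\label{prop:square}
If $1-\gamma$ is slowly null, then for every cycle $P$ the cycle $\Omega\Omega P$ is homotopic to the constant cycle $e$.
\end{prop}

\begin{proof}
Let $P$ be a cycle in any $\mathfrak P(K)$, and put $\eta_n=\sup_{r\geq n}\delta(P_r)$ for $n=0,1,2,\dots$. Then $\eta_n\to0$. By Proposition \ref{prop:key}, we can choose base point preserving homotopies $h_{n,t}$ from $\Omega_n$ to the constant map such that
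\begin{equation}\label{eq:small}
\sup\{\delta(h_{n,t}(Q)) : \delta(Q)\leq\eta_n,\ t\in[0,1]\}\longrightarrow0\qquad(n\to\infty).
\end{equation}
(For finitely many initial values of $n$ no estimate is needed; there we first deform $\Omega_n$ to $\Omega_{r}$ for a large $r$.) We make two claims.

\emph{Claim 1: $\Omega P$ is homotopic to a cycle that equals $e$ at every integer.} Define a map on $([0,\infty)\times\{0\})\cup(\{0,1,2,\dots\}\times[0,1])$ by
\[
(r,0)\mapsto\Omega_r(P_r),\qquad(n,t)\mapsto h_{n,t}(P_n).
\]
Extend it to $[0,\infty)\times[0,1]$ by retracting each square $[n,n+1]\times[0,1]$ onto its bottom and its two vertical sides. By \eqref{eq:Omega} and \eqref{eq:small}, the result is a homotopy of cycles. At $t=1$ it equals $e$ at every integer.

\emph{Claim 2: if $P_n=e$ for all $n$, then $\Omega P$ is homotopic to $e$.} For $r\in[n,n+1]$, use first the homotopy $\Omega_{(1-t)r+tn}(P_r)$ and then the homotopy $h_{n,t}(P_r)$. Both equal $e$ at $r=n$ and at $r=n+1$, so they are continuous on $[0,\infty)\times[0,1]$. By \eqref{eq:Omega} and \eqref{eq:small}, they are homotopies of cycles.

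By Claim 1, $\Omega P$ is homotopic to a cycle $P'$ to which Claim 2 applies. Hence $\Omega\Omega P$ is homotopic to $\Omega P'$, and therefore to $e$.
\end{proof}

\section{Main results}\label{sec:main}

We first state the result under the hypotheses that the proof actually uses.

\begin{thm}\label{thm:technical}
Let $G$ be a finitely generated group of finite Assouad--Nagata dimension which has a $\gamma$-element, and suppose that $1-\gamma$ is slowly null. Let $X$ be an admissible $G$-space. Then for every separable $G$-$C^*$-algebra $A$ and every separable nuclear $C^*$-algebra $B$, the map $\iota^*$ in \eqref{eq:res} is surjective and $\mu^*$ is an isomorphism.
\end{thm}

Hyperbolic groups satisfy these hypotheses by Lemma \ref{lem:AN} and Theorem \ref{thm:Laf}. So Theorem \ref{main} is a special case.

\begin{proof}[Proof of Theorem \ref{thm:technical}]
By Lemma \ref{lem:X}, it is enough to prove that $\iota^*$ is surjective. Since $B$ may be replaced by its suspension, we need only treat degree $0$.

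We may also assume that $A$ is unital. Indeed, the sequence
\[
0\to C^*_r(G,A)\to C^*_r(G,A^+)\to C^*_r(G)\to0
\]
is split exact, so every class over $C^*_r(G,A)$ extends to $C^*_r(G,A^+)$. If it extends further to $C^*_r(G,A^+\otimes C(X))$, we restrict that extension to $C^*_r(G,A\otimes C(X))$.

Now let $x\in KK_0(D,B)$. By Proposition \ref{prop:onto}, $x=\rho(P)$ for some cycle $P$. Applying Lemma \ref{lem:congr} twice shows that $x-\rho(\Omega\Omega P)$ lies in the image of $\iota^*$. By Proposition \ref{prop:square}, $\rho(\Omega\Omega P)=0$.
\end{proof}

Because coefficients are allowed, the result passes to products and subgroups.

\begin{cor}
The conclusion of Theorem \ref{main} holds for every subgroup $G$ of a finite product $\Gamma=G_1\times\dots\times G_n$ of hyperbolic groups.
\end{cor}

\begin{proof}
Let $X_i$ be admissible for $G_i$. Then $X=\prod X_i$ is admissible for $\Gamma$ and for $G$. A reduced crossed product by $\Gamma$ is an iterated crossed product, with the factors taken in any order. Adjoining the algebras $C(X_i)$ one at a time, we see from Theorem \ref{thm:technical} that \eqref{eq:res} is surjective for $\Gamma$.

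Apply this to the induced algebra $\operatorname{Ind}_G^\Gamma A$, and note that $(\operatorname{Ind}_G^\Gamma A)\otimes C(X)\cong\operatorname{Ind}_G^\Gamma(A\otimes C(X))$. Green's Morita equivalence between $C^*_r(\Gamma,\operatorname{Ind}_G^\Gamma A)$ and $C^*_r(G,A)$ is natural in $A$, so \eqref{eq:res} is surjective for $G$. The group $G$ is coarsely embeddable and thus has a $\gamma$-element. Now use Lemma \ref{lem:X}.
\end{proof}

\begin{cor}\label{cor:app}
Let $G$ be a hyperbolic group and $B$ a separable nuclear $C^*$-algebra.
\begin{enumerate}
\item The universal coefficient sequence
\begin{multline*}
0\to\operatorname{Ext}^1_{\mathbb Z}(K_{*+1}(C^*_r(G)),K_*(B))\to KK(C^*_r(G),B)\\
\to\operatorname{Hom}(K_*(C^*_r(G)),K_*(B))\to0
\end{multline*}
is exact.
\item If $G$ is torsion-free and $BG$ is a finite model for its classifying space, then
\[
KK_*(C^*_r(G),B)\cong K_*(C(BG)\otimes B).
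\]
In particular, $K^*(C^*_r(G))\cong K^*(BG)$, and the group of invertible elements in $\operatorname{Ext}(C^*_r(G))$ is isomorphic to $K^1(BG)$.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{lem:X}, the map $\iota\colon C^*_r(G)\to C^*_r(G,C(X))$ satisfies $j_r(\gamma')\otimes[\iota]=1$ and $[\iota]\otimes j_r(\gamma')=j_r(\gamma)$. The class $j_r(\gamma)$ acts as the identity on $K_*(C^*_r(G))$, since $G$ satisfies the Baum--Connes conjecture \cite{La02,MY}. It acts as the identity on $KK_*(C^*_r(G),B)$ by Theorem \ref{thm:technical}. So $\iota$ induces isomorphisms on $K_*(\cdot)$ and on $KK_*(\cdot,B)$. The algebra $C^*_r(G,C(X))$ belongs to an amenable groupoid, and so it satisfies the universal coefficient theorem \cite[Proposition 10.7]{Tu99}. This proves (1).

For (2), we have $\EG=EG$ and $RKK^G_*(EG;\C,B)\cong K_*(C(BG)\otimes B)$. The last assertion follows from Kasparov's identification of $K^1$ with the invertible part of $\operatorname{Ext}$.
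\end{proof}

\begin{rmk}
We do not know whether Theorem \ref{main} holds for lattices in simple Lie groups of higher rank. Lafforgue's strong property (T) obstructs homotopies as in Definition \ref{def:slow} (see \cite{La10}), so a different argument would be needed for them.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BCH} P. Baum, A. Connes and N. Higson, \emph{Classifying space for proper actions and $K$-theory of group $C^*$-algebras}, Contemp. Math. 167 (1994), 240--291.

\bibitem{DWW} M. Dadarlat, R. Willett and J. Wu, \emph{Localization $C^*$-algebras and $K$-theoretic duality}, Ann. K-Theory 3 (2018), 615--630.

\bibitem{EN} H. Emerson and B. Nica, \emph{$K$-homological finiteness and hyperbolic groups}, J. Reine Angew. Math. 745 (2018), 189--229.

\bibitem{Hi} N. Higson, \emph{Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. 10 (2000), 563--581.

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.

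\bibitem{HR} N. Higson and J. Roe, \emph{Amenable group actions and the Novikov conjecture}, J. Reine Angew. Math. 519 (2000), 143--153.

\bibitem{Ka80} G. Kasparov, \emph{Hilbert $C^*$-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory 4 (1980), 133--150.

\bibitem{Ka88} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147--201.

\bibitem{KS} G. Kasparov and G. Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. 158 (2003), 165--206.

\bibitem{La02} V. Lafforgue, \emph{$K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes}, Invent. Math. 149 (2002), 1--95.

\bibitem{La10} V. Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee et conjecture de Baum--Connes}, in: Quanta of Maths, Clay Math. Proc. 11 (2010), 323--345.

\bibitem{La12} V. Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. 6 (2012), 1--197.

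\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

\bibitem{MY} I. Mineyev and G. Yu, \emph{The Baum--Connes conjecture for hyperbolic groups}, Invent. Math. 149 (2002), 97--122.

\bibitem{Pu} M. Puschnigg, \emph{The Baum--Connes conjecture with coefficients for word-hyperbolic groups (after Vincent Lafforgue)}, S\'eminaire Bourbaki, no.~1062, arXiv:1211.6009.

\bibitem{Ro} J. Roe, \emph{Hyperbolic groups have finite asymptotic dimension}, Proc. Amer. Math. Soc. 133 (2005), 2489--2490.

\bibitem{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J. Cuntz)}, $K$-Theory 1 (1988), 549--573.

\bibitem{TXY} G. Tian, Z. Xie and G. Yu, \emph{Strong relative Novikov conjecture for coarsely embeddable groups}, arXiv preprint, 2023.

\bibitem{Tu99} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999), 215--264.

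\bibitem{Tu05} J.-L. Tu, \emph{The gamma element for groups which admit a uniform embedding into Hilbert space}, Oper. Theory Adv. Appl. 153 (2005), 271--286.

\bibitem{WY} R. Willett and G. Yu, \emph{Controlled $KK$-theory and a Milnor exact sequence}, arXiv:2011.10906.

\end{thebibliography}

\end{document}
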